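\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Sp}{\Sigma^\infty_+}
\newcommand{\Om}{\Omega^\infty_1}
\newcommand{\fs}[1]{\langle #1\rangle}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\nat}{nat}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cre}{cr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\numberwithin{equation}{section}

\title[The topological complexity of finding one root]
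{Polynomials with multiple roots and\\ the topological complexity of finding one root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the number of branchings that an algorithm needs in order to
approximate one root of every complex monic polynomial of degree $n$.
Vassiliev found this number when $n$ is a prime power. We determine it to
within one for all $n$. Each prime power $p^a$ exactly dividing $n$ contributes
$p^a$ if $n<p^{a+1}$, and $p^a+p^{a-1}$ otherwise. The number of branchings
differs from the largest contribution by at most one.

The lower bound comes from Fermat quotients. For the upper bound we combine the
Goodwillie tower with a filtration by the number of distinct roots.
\end{abstract}

\maketitle

\section{Introduction.}

Fix $n\geq2$, and identify $\C^n$ with the space of complex monic polynomials
of degree $n$. This space is stratified by the multiplicities of the roots.
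Arnold \cite{Ar} studied the homology of the strata as a source of obstructions
to expressing roots through simpler functions. Kozlov \cite{Ko} showed that
the simple rational answer found by Arnold does not extend to all strata. Here
we return to the complexity of the roots themselves, in the form introduced by
Smale \cite{Sm}.

An {\it $\eps$-root} of $f$ is a complex number at distance less than $\eps$
from a root of $f$. An {\it algorithm} is a finite rooted tree whose nodes either
evaluate real rational functions or branch in two according to an inequality.

\begin{df}
Let $\tau(n,\eps)$ be the least number of branching nodes in an algorithm
which outputs an $\eps$-root of every $f\in\C^n$ with coefficients of modulus
at most~$1$. The {\bf topological complexity of finding one root} is
$\tau(n)=\sup_{\eps>0}\tau(n,\eps)$.
\end{df}

\begin{thm}[Vassiliev \cite{V1,V2}]
We have $\tau(n)\leq n-1$, with equality if $n$ is a prime power.
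\end{thm}

By raising polynomials to a power, one deduces $\tau(n)\geq q-1$ for every
prime power $q$ dividing $n$. For the related problem of ordering all roots of a
square-free polynomial, the Schwarz genus was recently computed by Baris
\cite{Ba} and by Callegaro and Salvetti \cite{CS}. They use a transfer in the
metastable range. For one root, this range only includes bounds of about $n/2$
or more.

For a prime $p$ dividing $n$, let $a=v_p(n)$ be its exponent in $n$, and set
\[
\kappa_p(n)=\begin{cases}p^a,&\text{if }n<p^{a+1};\\
p^a+p^{a-1},&\text{if }n>p^{a+1},\end{cases}
\qquad\qquad \kappa(n)=\max_{p\mid n}\kappa_p(n).
\]

\begin{thm}\label{main}
For every $n\geq2$ we have
\[
\kappa(n)-1\leq\tau(n)\leq\kappa(n)+1.
\]
\end{thm}

For example, $11\leq\tau(360)\leq13$. For $n=3\cdot2^a$, $a\geq1$, the
complexity is within one of $n/2$, so Vassiliev's lower bound can be too small
by a factor approaching $3/2$. For $n=\operatorname{lcm}(1,\dots,m)$ the
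complexity has order $\log n$. We do not decide which of the three permitted
values occurs for a general $n$.

The sections are organized as follows.

In Section 2 we fix the terminology of contingency matrices and Taylor towers.

In Section 3 we express $\tau(n)$ through a finite diagram recording the
collisions of roots, and compute the cohomology of this diagram.

In Section 4 we prove the lower bound.

In Section 5 we construct a category of filtered spaces. It lets us keep track
of how many distinct roots take part in an obstruction class.

In Section 6 we solve the obstruction problem belonging to the empty set of
roots. This is the central step. We show that an infinite sequence of
obstructions is governed by an elementary algebraic structure, in which only
the first of them matters.

In Section 7 we show that the remaining obstructions vanish for dimensional
reasons. This gives the upper bound.

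\section{Terminology.}

\subsection{Contingency matrices.}

Let $x_1<\dots<x_u$ and $y_1<\dots<y_v$ be the distinct real and imaginary
parts of the roots of $f$. The {\it contingency matrix} $M(f)$ has as its
$(i,j)$ entry the multiplicity of $x_i+\sqrt{-1}\,y_j$. The polynomials with
a given matrix form an open cell of dimension $u+v$. Its closure is
parametrized homeomorphically by allowing weak inequalities, and its faces are
obtained by adding together adjacent rows or columns; see
\cite[Proposition 4.1]{KS}.

Let $\cP_n$ be the poset of these matrices, with an arrow $M\to N$ when $N$ is
a face of $M$. It has a terminal object. Let $\Phi(M)$ be the set of positions
of the nonzero entries of $M$. An arrow $M\to N$ induces a surjection
$\Phi(M)\to\Phi(N)$. We call the functor $\Phi$ the {\it diagram of roots}.

\subsection{Functors and Taylor towers.}

We work in $\infty$-categories \cite{Lu}, so limits, fibers and tensor products
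are derived. We write $\Sph$ for the sphere spectrum, $\map$ and $\nat$ for
spectra of maps and of natural transformations, and $E^\vee=\map(E,\Sph)$.
A spectrum is {\it $c$-connective} if its homotopy groups vanish below degree
$c$.

The letter $T$ denotes a variable finite complex, unbased and possibly empty.
Its $k$-fold join is $T^{*k}$. Its unreduced suspension $\wt T$ is based at one
pole, and the other pole is called $t$. Thus $\wt\emptyset=S^0$ and
$\wt{T*T'}\simeq\wt T\wedge\wt{T'}$.

A map of functors of $T$ has {\it order $m$} if, for some constant $b$, it is
$(mc-b)$-connected on $c$-connected $T$ for all large $c$. A functor has order
$m$ if its map to a point does. We write $P_w$ for Goodwillie's $w$-excisive
approximation. We need three standard facts.

\smallskip
\noindent(G1) $P_w$ inverts maps of order $w+1$. It commutes with finite limits
and with precomposition by a join $S*(-)$. For spectrum-valued functors it
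commutes with colimits. The smash product of an $i$-excisive and a $j$-excisive
functor to spectra is $(i+j)$-excisive. See \cite{Go}.

\smallskip
\noindent(G2) The functors $I_i=P_i(\mathrm{Id})$ fit into fiber sequences
\[
I_i(Y)\to I_{i-1}(Y)\to\Omega^\infty L_i(Y),\qquad
L_i(Y)=\Sigma\bigl(\partial_i\wedge(\Sigma^{-1}\Sigma^\infty\wt Y)^{\wedge i}\bigr)_{h\Sigma_i}.
\]
Here $\partial_i$ is a finite wedge of spheres of dimension $1-i$, built from
the partition lattice $\Pi_i$. For $i=1$ the second map is the point $t$.
If $Y$ is $c$-connected, $c\geq1$, then $Y\to I_i(Y)$ is
$(i+1)c$-connected. See \cite{Go,AM} and \cite[Theorem 6.1.2.4]{Lu}.

\smallskip
\noindent(G3) For a map of spectra $E\to\Sph$ with fiber $\bar E$, let $\Om E$
be the fiber of $\Omega^\infty E\to\Omega^\infty\Sph$ over $1$. The functor
$E\mapsto\Sp\Om E$ has a Taylor tower $\Theta_m(E)$ with layers
$(\bar E^{\wedge m})_{h\Sigma_m}$. If $\bar E$ is $c$-connective, $c\geq1$,
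then the map to $\Theta_m(E)$ is $(m+1)c$-connected. See \cite{AK}.

\section{The diagram of roots.}

\subsection{Reformulation in the language of joins.}

The next proposition adapts Schwarz's join criterion to polynomials with
multiple roots.

\begin{prop}\label{join}
We have $\tau(n)<k$ if and only if $\lim_{\cP_n}\Phi^{*k}$ is nonempty.
\end{prop}

\begin{proof}
First, $\tau(n)<k$ if and only if, for each $\eps$, the compact set of inputs
is covered by $k$ open sets carrying continuous $\eps$-roots. Indeed, the
formula at a leaf of an algorithm gives an $\eps$-root on an open set
containing the inputs which reach that leaf. Conversely, shrink such a cover
to a cover by sets $\{h_i\geq0\}$, with $h_i$ real polynomials. Approximate the
$\eps$-roots on these compact sets by polynomials, and test
$h_1,\dots,h_{k-1}$ in turn.

Let $D_N$ be the order complex of $\{M\mid M\to N\}$. A point of the limit is
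represented by maps $s_N:D_N\to\Phi(N)^{*k}$ compatible with all arrows.

Suppose $\tau(n)<k$. Choose a polynomial with small roots in each cell, and
interpolate linearly in the coordinates $x_i,y_j$. This maps the order complex
of $\cP_n$ into the set of inputs, and maps $D_N$ into the open star of $N$.
On this star the roots fall into disjoint, continuously varying groups indexed
by $\Phi(N)$. By compactness, for small $\eps$ these groups are more than
$2\eps$ apart on $D_N$. An $\eps$-root then selects a group in a locally
constant way. A partition of unity gives the maps $s_N$.

Conversely, suppose that the $s_N$ are given. For $0<u<\eps$, obtain $M_u(f)$
from $M(f)$ by merging adjacent rows or columns whose coordinates differ by at
most $u$. These matrices form a chain; let $N(f)$ be its last element. The
formula
\[
\rho(f)=\frac1\eps\int_0^\eps[M_u(f)]\,du
\]
defines a continuous map to the order complex. Write
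$s_{N(f)}(\rho(f))=\sum_{i=1}^k t_i(f)c_i(f)$. Each $c_i(f)$ stands for a group
of roots of diameter less than $2n\eps$.

If $f'$ is close to $f$, there is an arrow $N(f)\to N(f')$. If also $t_i(f)>0$,
the continuity of $s_{N(f')}$ shows that $t_i(f')>0$ and that $c_i(f')$ is the
image of $c_i(f)$. Hence a fixed root in $c_i(f)$ is within $3n\eps$ of all
roots in $c_i(f')$. This condition is convex, so a partition of unity gives
a continuous $3n\eps$-root on $\{t_i>0\}$. These $k$ open sets cover $\C^n$.
\end{proof}

\subsection{The cohomology of the diagram.}

Let $A$ be a $\Sigma_l$-module. For a finite set $S$, put
$A[S]=\Z\operatorname{Inj}(\{1,\dots,l\},S)\otimes_{\Sigma_l}A$. A map of sets
acts by composition, and gives zero when the composite is not injective.
Let $\Br_l$ be the braid group.

\begin{prop}\label{coh}
For $l\leq n$ we have $\lim^j_{\cP_n}A[\Phi]\cong H^j(\Br_l;A)$. For $l>n$
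these limits vanish. In particular, they vanish whenever $j\geq l\geq1$.
\end{prop}

\begin{proof}
The open star of each cell is a contractible open subset of $\C^n$. By
Poincar\'e duality on the stars, the sums
$\bigoplus_{\operatorname{codim}M=j}\Z\operatorname{Hom}(M,-)$, with the
cellular incidence numbers, form a projective resolution of the constant
functor. Hence the limits are the cohomology of the complex
$\bigoplus_{\operatorname{codim}M=j}A[\Phi(M)]$.

This is the cellular Borel--Moore chain complex, with coefficients in $A$, of
the space of pairs $(f,U)$, where $U$ is a set of $l$ distinct roots of $f$.
Division of $f$ by $\prod_{u\in U}(z-u)$ identifies this space with the product
of $\C^{n-l}$ and the space of $l$-element subsets of $\C$. Now apply
Poincar\'e duality. For $l\geq1$, the second factor is a $K(\Br_l,1)$ with the
homotopy type of an $(l-1)$-dimensional complex.
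\end{proof}

\section{The lower bound.}

\subsection{A ring attached to the diagram.}

Fix a prime $p$, and use coefficients $\Z_{(p)}$ in this section. A
{\it $\delta$-ring}, in the sense of Joyal, is a commutative ring with an
operation $\delta$ obeying the universal identities which make
$x\mapsto x^p+p\delta(x)$ a ring endomorphism. On $\Z_{(p)}$ we have
$\delta(c)=(c-c^p)/p$, so $v_p(\delta c)=v_p(c)-1$ if $v_p(c)\geq1$. Free
$\delta$-rings are polynomial rings. Thus pushouts of simplicial $\delta$-rings
are derived tensor products.

Let $\cR(T)$ be the simplicial polynomial ring on the simplices of $\wt T$,
with the base point set equal to $0$. It has a unique $\delta$-structure for
which $\delta$ vanishes on monomials. We call the polynomial degree
{\it weight}, and indicate it by a subscript. For finite sets we have
\[
\cR(S)_w/t\,\cR(S)_{w-1}\simeq\textstyle\bigwedge^w(\Z_{(p)}S)[w],\qquad
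\cR(S\sqcup S')=\cR(S)\otimes_{\Z_{(p)}[t]}\cR(S').
\]
Put $R(n)=\lim_{\cP_n}\cR(\Phi)$. By Proposition \ref{coh},
\begin{equation}\label{grR}
\pi_j\bigl(R(n)_w/tR(n)_{w-1}\bigr)=H^{w-j}(\Br_w;\pm\Z_{(p)})
\qquad(w\leq n),
\end{equation}
where $\pm$ denotes the sign representation. For $w>n$ the quotient is zero.
In particular, the limit of chain complexes is connective, and agrees with the
limit of simplicial $\delta$-rings.

For $M\in\cP_n$, add up the edges of $\wt{\Phi(M)}$, with the multiplicities
of the roots as coefficients. These sums are compatible, and define a path
$\eta$ from $0$ to $nt$ in $R(n)_1$.

\begin{prop}\label{pi0}
Let $a=v_p(n)$, and let $\mathfrak a_a$ be the ideal generated by
$p^{a-i}t^{p^i}$, $0\leq i\leq a$. Then
$\pi_0R(n)=\Z_{(p)}[t]/\mathfrak a_a$, and $\pi_1R(n)_w=0$ for $w<p^{a+1}$.
\end{prop}

\begin{proof}
For $w\geq2$, the group $H^{w-1}(\Br_w;\pm\Z_{(p)})$ is $\Z/p$ if $w$ is
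a power of $p$, and is zero otherwise \cite{V1}. For $w=1$ it is free on
$\eta$. The exact sequences given by \eqref{grR} show that $t^w$ generates
$\pi_0R(n)_w$, and that this group has order $p^a$ for $w=1$. Afterwards the
order can drop only at powers of $p$, and only by a factor $p$.

Applying $\delta^i$ to the relation $nt=0$ gives $\delta^i(n)t^{p^i}=0$, and
$v_p(\delta^i(n))=a-i$ for $i\leq a$. So the order does drop at each of
$p,\dots,p^a$. This computes $\pi_0$. It also shows that the connecting maps
into $\pi_0$ are injective for $w<p^{a+1}$. The assertion on $\pi_1$ follows by
induction on $w$.
\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{main}.}

Suppose $\tau(n)<k$. Let $p\mid n$, $a=v_p(n)$ and $q=p^a$. We must show that
$k\geq\kappa_p(n)$.

A point of $S^{*k}$ gives a path between the poles of
$\wt{S^{*k}}\simeq\wt S^{\wedge k}$. Multiplication maps $\wt S^{\wedge k}$
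into $\cR(S)_k$, and $\delta$ vanishes identically on the image. Hence
Proposition \ref{join} gives a path $\xi$ from $0$ to $t^k$ in $R(n)_k$ for
which the loop $\delta(\xi)$ is null-homotopic. By Proposition \ref{pi0},
$k\geq q$.

It remains to treat the case $n>pq$. Assume $k<q+q/p$. Then $k<pq$, so
$\pi_1R(n)_k=0$. Therefore $\xi$ is homotopic, with fixed ends, to $x(\eta)$,
where
\[
x(y)=t^{k-q}\,\delta^a(y)/\delta^a(n).
\]
Thus the loop $\delta(x(\eta))$ is null-homotopic.

Put $n_1=pq$ and $n_2=n-pq$; their valuations are $a+1$ and $a$. Block sum of
matrices is a map $\cP_{n_1}\times\cP_{n_2}\to\cP_n$. Since finite limits of
chain complexes commute with tensor products, it induces maps of simplicial
$\delta$-rings
\[
R(n)\to R(n_1)\otimes_{\Z_{(p)}[t]}R(n_2)\to
\pi_0R(n_1)\otimes_{\Z_{(p)}[t]}\pi_0R(n_2).
\]
The group $\pi_1$ of the last ring is
$\operatorname{Tor}_1=(\mathfrak a_{a+1}\cap\mathfrak a_a)/\mathfrak a_{a+1}\mathfrak a_a$.

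The image of $\eta$ is homotopic to a path from $0$ to $n_1t$ in the first
factor, followed by a path from $n_1t$ to $nt$ in the second. So the loop
$\delta(x(\eta))$ goes from $0$ to $\delta(x(n_1t))$ in the first factor and
returns in the second. Its class in $\operatorname{Tor}_1$ is, up to sign,
\[
\delta(x(n_1t))=\delta(c)\,t^{pk},\qquad c=\delta^a(pq)/\delta^a(n).
\]
Since $v_p(c)=1$, the number $\delta(c)$ is a unit. Hence
$t^{pk}\in\mathfrak a_{a+1}\mathfrak a_a$. Modulo $p$ this ideal is generated by
$t^{pq+q}$. So $pk\geq pq+q$, a contradiction. \qed

\section{Filtered spaces.}

Spaces can be studied as coalgebras over $\Sigma^\infty\Omega^\infty$; see
\cite{AC,He} for this approach to Taylor towers. We need a version in which the
underlying spectrum is filtered.

\subsection{A comonad on towers.}

Let $\cV$ be the category of towers $E=(\dots\to E_1\to E_0=\Sph)$ of spectra
which are bounded below. We call the index {\it weight}, and write $\gr_jE$ for
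the fiber of $E_j\to E_{j-1}$. The formula $C_0(E)_w=\Sp\Om E_w$ defines
a comonad on $\cV$. By (G3), $\Theta_w(E_w)$ has a natural finite filtration
whose quotients are $\Sph$ and the spectra
\begin{equation}\label{pieces}
G_{m,j}(E)=\Bigl(\bigoplus_{\substack{j_1+\dots+j_m=j\\1\leq j_1,\dots,j_m\leq w}}
\gr_{j_1}E\wedge\dots\wedge\gr_{j_m}E\Bigr)_{h\Sigma_m},\qquad1\leq m\leq w.
\end{equation}

A {\it curve} is a functor $T\mapsto\gamma(T)\in\cV$ such that each $\gamma_w$
is $w$-excisive. An endofunctor of $\cV$ is {\it tame} if it takes curves to
curves.

\begin{prop}\label{comonad}
There is a map of comonads $C_0\to C$, with $C$ tame, such that $C(E)_w$ is
obtained from $\Theta_w(E_w)$ by discarding the quotients \eqref{pieces} with
$j>w$. If $\gamma$ is a curve with each $\gr_j\gamma$ homogeneous of degree
$j$, then $C_0(\gamma)_w\to C(\gamma)_w$ has order $w+1$.
\end{prop}

\begin{proof}
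Every tower $E$ lies on a curve $\gamma^E$, natural in $E$. It is defined by
$\gamma^E_0=\Sph$ and
\[
\gamma^E_j(T)=\gamma^E_{j-1}(T)\times_{E_{j-1}\wedge\wt T^{\wedge j}}
(E_j\wedge\wt T^{\wedge j}),
\]
where the map from $\gamma^E_{j-1}$ is its projection to
$E_{j-1}\wedge\wt T^{\wedge(j-1)}$ followed by $t$. We have
$\gamma^E(\emptyset)=E$ and $\gr_j\gamma^E=\gr_jE\wedge\wt T^{\wedge j}$.

For a functor $G$ from $\cV$ to towers, put
$G^\sharp(E)_w=P_w(G(\gamma^E)_w)(\emptyset)$. There is a natural map
$G\to G^\sharp$, which is an equivalence if $G$ is tame. Set $C=C_0^\sharp$.
By (G1) and (G3), we may replace $\Sp\Om$ by $\Theta_w$ in the definition of
$C(E)_w$. The functor $G_{m,j}(\gamma^E)$ is homogeneous of degree $j$, so
$P_w$ keeps exactly the quotients with $j\leq w$. This describes $C$.
Tameness follows from (G1). The assertion on the order follows from (G3),
since $G_{m,j}(\gamma)$ has order $j$.

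Applying that assertion to $\gamma^E$, we see that $\sharp$ takes the map
$C_0\to C$ to an equivalence. Also $C\to C^\sharp$ is an equivalence. It follows
that $\Map(C,G)\simeq\Map(C_0,G)$ for every tame $G$. In other words, $C$ is
initial among tame functors under $C_0$. These form a monoidal category under
composition, because $C_0$ is a comonad. An initial object of a monoidal
category has a unique coalgebra structure; see \cite[\S\S2.2.2, 3.2.2]{Lu} for
the dual statements. This makes $C_0\to C$ a map of comonads.
\end{proof}

\begin{df}
A {\bf filtered space} is a $C$-coalgebra $X$ in $\cV$.
\end{df}

For a spectrum $E$ which is bounded below, and $w\geq1$, let $\cK(E,w)$ be the
cofree coalgebra on the tower which is $\Sph$ in weights below $w$, and
$\Sph\oplus E$ in the other weights. Then
\begin{equation}\label{cofree}
\Map(X,\cK(E,w))=\Omega^\infty\map(X_w,E).
\end{equation}

\subsection{The filtered space of a functor.}

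Let $F$ be a space-valued functor of $T$ with $F(*)\simeq*$, such that the
$P_w\Sp F$ have values which are bounded below. The tower equal to $\Sp F$ in
all positive weights is a $C_0$-coalgebra, hence a $C$-coalgebra. The curve
$(P_w\Sp F)_w$ is initial among curves under this tower. Since $C$ preserves
curves, this curve inherits a coalgebra structure, naturally in $F$.
Evaluation at $T=\emptyset$ gives a filtered space $\fs F$ with
\[
\fs F_w=(P_w\Sp F)(\emptyset).
\]
The filtered space $*=\fs*$ is terminal. As $\emptyset$ is initial, there is
a natural map
\begin{equation}\label{points}
F(\emptyset)=\Map(*,F)\to\Map(*,\fs F).
\end{equation}

Call a spectrum-valued functor $G$ {\it convergent} if each $P_wG$ has values
which are bounded below and $G\to P_wG$ has order $w+1$. Call $F$ {\it good} if
it has order $1$ and $\Sp F$ is convergent.

\begin{prop}\label{limits}
{\rm(a)} If $G$ is convergent and $G(*)=\Sph$, then $\Om G$ is good, and
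$\fs{\Om G}$ is cofree on the tower $(P_wG(\emptyset))_w$.

{\rm(b)} Finite limits of good functors are good, and are preserved by
$F\mapsto\fs F$. Moreover, $\fs{F\times_HF'}_w$ is the totalization of
$\fs{F\times H^\bullet\times F'}_w$, and this totalization is finite.
\end{prop}

\begin{proof}
(a) Let $\gamma=(P_wG)_w$. Both maps
$\Sp\Om G\to C_0(\gamma)_w\to C(\gamma)_w$ have order $w+1$, and the last
functor is $w$-excisive. So it is $P_w\Sp\Om G$. This identification is the
coalgebra map induced by the counit $\Sp\Om G\to G$.

(b) A smash product of convergent functors is convergent, so products of good
functors are good. Write $Q=\Om\Sp$. The cosimplicial resolutions
$F\to Q^{\bullet+1}F$ and $F'\to Q^{\bullet+1}F'$ split after applying $\Sp$,
and so does their product. Hence all three become limit diagrams of filtered
spaces. By (a), the products $Q^mF\times Q^mF'$, $m\geq1$, are preserved.
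Therefore $F\times F'$ is preserved.

For highly connected $T$, the space $H(T)$ is simply connected. The
Eilenberg--Moore theorem then gives
$\Sp(F\times_HF')\simeq\operatorname{Tot}\Sp(F\times H^\bullet\times F')$.
The $m$-th normalized term, even after the shift by $m$, has order $m$, with
connectivity growing in $m$. Thus the pullback is good, and $P_w$ of it is the
stated totalization, whose normalized terms vanish for $m>w$.

Smash products and homotopy orbits take cosimplicial spectra with finitely many
nonzero normalized terms to others of the same kind, and preserve their
totalizations. By Proposition \ref{comonad}, so do all iterates of $C$, in each
weight. Hence our totalization is a limit in the category of coalgebras. Since
products are preserved, this limit is $\fs F\times_{\fs H}\fs{F'}$.
\end{proof}

We shall also use that $\gr\fs{F\times F'}$ is the graded smash product of
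$\gr\fs F$ and $\gr\fs{F'}$. This follows by multiplying the Taylor towers.

\section{Maps to the sphere of dimension $-1$.}

\subsection{Formulation of the theorem.}

Fix $\kappa\geq1$, and put
\[
Z=\fs{T^{*\kappa}},\qquad Z_i=\fs{I_i(T^{*\kappa})},\qquad L_i=L_i(\emptyset).
\]
Thus $Z_w=\Sph$ for $w<\kappa$, and the underlying tower of $Z$ is zero from
weight $\kappa$ on. From now on, $Z_i$ always denotes the filtered space just
defined. By (G2) and Proposition \ref{limits} there are fiber sequences
\begin{equation}\label{tower}
Z_i\to Z_{i-1}\to\cK(L_i,i\kappa).
\end{equation}

\begin{thm}\label{sphere}
Let $X$ be a filtered space such that each $X_w$ is a finite spectrum,
$X_w^\vee$ is $1$-connective for $w\geq\kappa$, and $X_w=0$ for $w\geq n$.
Assume that for every prime $p$ with $p\kappa<n$ there is an integer $q\geq1$
such that
\[
q+q/p\leq\kappa,\qquad\text{and}\qquad X_q\to\Sph\text{ is null after localization at }p.
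\]
Then there is a compatible sequence of maps $X\to Z_i$, $i\geq1$.
\end{thm}

\subsection{Auxiliary propositions.}

\begin{prop}\label{layers}
Let $i>1$. If $i$ is not a prime power, then $L_i=0$. If $i=p^r$, then the
homology groups of $L_i$ are finite $p$-groups, and there is a map
$L_i\to\Sigma^{-2r}H\F_p$ with $0$-connective fiber.
\end{prop}

\begin{proof}
The spectrum $L_i(S^{2N-1})$ is obtained from $L_i$ by twisting with $N$ copies
of the complex permutation bundle. The Thom isomorphism identifies their
cohomology, up to a shift. It respects Steenrod operations in any given range
if $N$ is divisible by a high power of $p$. So the results of Arone and Mahowald
on odd spheres \cite[Theorems 3.13, 3.16, 3.17]{AM} give the following.

The cohomology $H^*(L_i;\F_p)$ is zero unless $i$ is a power of $p$. For
$i=p^r$ and odd $p$, it has one basis element in degree
$-2r+\sum_j(2(p-1)s_j+e_j)$ for each sequence $(e_1,s_1,\dots,e_r,s_r)$ with
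$e_j\in\{0,1\}$, $s_r\geq0$ and $s_j\geq ps_{j+1}+e_{j+1}$. For $p=2$ the
degrees are $-2r+\sum_js_j$, with $s_r\geq0$ and $s_j\geq2s_{j+1}$. Finally,
it is free over the subalgebra of the Steenrod algebra $\mathcal A$ generated
by the elements of degree less than $2p^{r-1}(p-1)$.

These sequences index all admissible monomials of degree less than $2p^r-1$.
Consider the map $\mathcal A\to H^{*-2r}(L_i;\F_p)$ given by acting on the
bottom class. Its two sides have equal dimensions in degrees at most $2r$.
By freeness it is injective in these degrees, except possibly in degree $2r$
when $p=2$ and $r\leq2$.

In those two cases we use the description of the layer as a summand of a Thom
spectrum over $B(\Z/2)^r$, due to Arone and Dwyer \cite{AD}. It embeds the
cohomology, up to a shift, in $\omega^{-1}\F_2[x_1,\dots,x_r]$, where $\omega$
is the product of the nonzero linear forms. The bottom class has degree $-r$
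there. For $r=1$ we have $Sq^2(x^{-1})=x\neq0$. For $r=2$, the bottom class is
$1/xy$ after a linear change of variables. The elements
\[
Sq^4(1/xy)=\sum_{b+c=4}x^{b-1}y^{c-1},\qquad Sq^3Sq^1(1/xy)=x^2+y^2
\]
are independent.

So the map is always bijective in degrees at most $2r$. Since $L_i$ is bounded
below and of finite type, the Hurewicz theorem finishes the proof.
\end{proof}

Fix $p$ for the rest of this subsection. Consider commutative
$\F_p[t]$-algebras graded by nonnegative weights, where $t$ has weight $1$ and
the part of weight $0$ is $\F_p$. We call such an algebra {\it Boolean} if
\[
x^p=t^{(p-1)w}x\qquad\text{for every $x$ of weight $w$}.
\]
These are mod $p$ counterparts of the filtered ring of integer-valued
polynomials; compare \cite{MRT}, and \cite{Ho} for binomial rings as models of
spaces. The free Boolean algebra on one generator of weight $w$ is
$\F_p[t,x]/(x^p-t^{(p-1)w}x)$. It is flat over $\F_p[t]$. Hence colimits of
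simplicial Boolean algebras are computed on the underlying simplicial
$\F_p[t]$-algebras.

Let $B(d,w)$ be the free simplicial Boolean algebra on a class of homotopy
degree $d$ and weight $w$. To {\it cone off} such a class is to take the pushout
along the augmentation $B(d,w)\to\F_p[t]$. Let $J_w$ be the filtered space of
the James construction $J(\wt T^{\wedge w})$.

\begin{prop}\label{bool}
For every filtered space $X$, the spaces
$\cO(X)_w=\Omega^\infty\map(X_w,H\F_p)$ form a simplicial Boolean algebra,
naturally in $X$. We have
\[
\cO(J_w)=\bigotimes_{j\geq0}B(0,p^jw),\qquad
\cO(Z\times J_w^m)=\cO(J_w)^{\otimes m}/t^\kappa .
\]
\end{prop}

\begin{proof}
The space $\cO(X)_w$ is represented by $\cK_w=\cK(H\F_p,w)$, which is the
filtered space of $\Omega^\infty(H\F_p\wedge\wt T^{\wedge w})$. Addition,
multiplication in $H\F_p$, and the point $t$ give operations on the objects
$\cK_w$. The underlying tower of a finite product of these objects is
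connective. By \eqref{cofree}, the mapping spaces between such products are
discrete. So we only need to check the identities of a Boolean algebra, and no
higher coherences.

The identities hold on the points \eqref{points}, where the operations are
those of $\F_p$ with $t=1$. We show that points detect operations. The monoid
map $J_w\to\cK_w$ induces $\Sph\to(H\F_p^{\wedge j})_{h\Sigma_j}$ on
$\gr_{jw}$, and this is onto on $\pi_0$. Therefore restriction
$\cO(\prod\cK_{w_i})\to\cO(\prod J_{w_i})$ is injective. By the stable splitting
of the James construction, $\cO(\prod J_{w_i})$ is free over $\F_p[t]$ on the
products of James--Hopf classes. On the points $\prod J(S^0)=\prod\mathbb N$
these are the functions $\prod\binom{y_i}{j_i}$, of weight $\sum j_iw_i$.
They are linearly independent, as required.

By Lucas' theorem, the classes $\binom y{p^j}$ freely generate $\cO(J_w)$ as
a Boolean algebra. The last formula follows from the same splitting and the
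cofiber sequence $T^{*\kappa}_+\to S^0\to\wt T^{\wedge\kappa}$.
\end{proof}

Write $\Lambda=\F_p[t]/t^\kappa=\cO(Z)$. Let $\Sym(o)$ denote the free
simplicial commutative $\F_p$-algebra on a class $o$.

\begin{prop}\label{res}
There are simplicial Boolean algebras
$\F_p[t]=A_{-1}\to A_0\to A_1\to\cdots$ and classes
$o_r\in\pi_{2r}A_{r-1}$ of weight $p^r\kappa$, with $o_0=t^\kappa$, such that
$A_r$ is obtained by coning off $o_r$, and
\[
A_r\simeq\Lambda\otimes_{\F_p}\Sym(o_{r+1})\qquad(r\geq0)
\]
as simplicial graded $\F_p[t]$-algebras.
\end{prop}

\begin{proof}
For a vector space $V$ of weight $w$, the map $v\mapsto v^p-t^{(p-1)w}v$ into
$\Sym(V)[t]$ is linear, and takes a basis to a regular sequence. The free Boolean
algebra on $V$ is the quotient by this sequence. This is natural in $V$, so it
extends to simplicial vector spaces.

It follows that coning off a class of degree $d$ and weight $w$ in Boolean
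algebras amounts to two steps in commutative algebras. First we cone off the
class itself. Then we cone off a class of degree $d+1$ and weight $pw$.

By induction, the first step applied to $o_r$ gives $\Lambda$. The second class
lies in $\pi_{2r+1}\Lambda=0$. So the second step freely adjoins a class
$o_{r+1}$ of degree $2r+2$ and weight $p^{r+1}\kappa$.
\end{proof}

Let $k_r\in\pi_{2r}\cO(Z_{p^r-1})_{p^r\kappa}$ be the composite of the second
map in \eqref{tower} with the map of Proposition \ref{layers}. We are free to
multiply it by a unit. For $r=0$ we use $\Sph\to H\F_p$, so $k_0=t^\kappa$.
The class $k_r$ has a tautological null-homotopy on $Z_{p^r}$.

\begin{prop}\label{compare}
There are compatible Boolean maps $A_r\to\cO(Z_{p^r})$ such that the composite
$A_{r-1}\to\cO(Z_{p^r-1})$ takes $o_r$ to $k_r$, and its extension to $A_r$ is
given by the tautological null-homotopy.
\end{prop}

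\begin{proof}
The case $r=0$ is clear. Let $r\geq1$ and $i=p^r$, and assume that
$A_{r-1}\to\cO(Z_{i/p})$ has been constructed.

By (G2) and the Blakers--Massey theorem, the map from the cofiber of
$\Sp Y\to\Sp I_{i-1}(Y)$ to $L_i(Y)$ has order $i+1$ in $Y$. Substitute
$Y=T^{*\kappa}$. Since the tower of $Z$ is zero in weight $i\kappa$, we get
$(Z_{i-1})_{i\kappa}\simeq L_i$. So $k_r$ spans the group
$\pi_{2r}\cO(Z_{i-1})_{i\kappa}\cong\F_p$.

For $i/p<j<i$ the spectrum $L_j$ is $\F_p$-acyclic. Proposition \ref{limits}(b)
then gives $\cO(Z_{i/p})\simeq\cO(Z_{i-1})$. Hence it suffices to prove that the
image of $o_r$ in $\cO(Z_{i/p})$ is nonzero.

Put $w=p^{r-1}\kappa$ and $W=Z\times\Omega^{2r-1}J_w$. Apply
Proposition \ref{limits}(b) to each of the $2r-1$ loop coordinates. This
expresses the cochains of $W$ as an iterated realization of the cochains of the
products $Z\times J_w^m$. These are discrete, and are given by Proposition
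\ref{bool}. We obtain
\[
\cO(W)\simeq\Lambda\otimes\bigotimes_{j\geq0}B(2r-1,p^jw).
\]
In particular, $\Lambda\otimes B(2r-1,w)$ is a retract of $\cO(W)$. Let $u$ be
its generator.

The first James--Hopf class is a map $J_w\to\cK(\Sph,w)$. Loop it $2r-1$ times
and compose with the bottom cell $\Sph^{1-2r}\to\Sigma^{-1}L_{i/p}$. This gives
a map $W\to\Omega\cK(L_{i/p},w)$. Use it to change the map
$W\to Z\to Z_{i/p}$, by the action in \eqref{tower}. The projection to
$Z_{i/p-1}$ is unchanged, and the null-homotopy of $k_{r-1}$ changes by a unit
multiple of $u$. Therefore the new map induces the composite
\[
A_{r-1}\to A_{r-1}\otimes_{A_{r-2}}\Lambda\simeq
\Lambda\otimes B(2r-1,w)\to\cO(W).
\]

It remains to see that the first arrow does not kill $o_r$. Take cotangent
complexes over $\F_p[t]$, and tensor them with $\F_p$. By Proposition
\ref{res}, those of $A_{r-2}$ and $\Lambda$ vanish in weight $p^r\kappa$. So the
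first arrow is an equivalence on cotangent complexes in this weight. The class
$o_r$ is nonzero there, because it is a free generator of $A_{r-1}$ over
$\Lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{sphere}.}

Call a prime $p$ {\it active} if $p\kappa<n$. For each active $p$, choose
a $p$-local null-homotopy $\xi_p$ of $X_q\to\Sph$. Let $A'$ be the Boolean
algebra obtained from $\F_p[t]$ by coning off $t^q$. The reduction of $\xi_p$
gives a map $A'\to\cO(X)$.

By Proposition \ref{res}, with $q$ in place of $\kappa$, the algebra $A'$ is
$\F_p[t]/t^q$ with a freely adjoined class of degree $2$ and weight $pq$. The
$r$-th derived symmetric power of $\F_p[2]$ is $\F_p[2r]$. Hence $\pi_{2r}A'$
lies in weights less than $rpq+q$. For $r\geq1$ we have
$p^r\kappa\geq p^rq+p^{r-1}q\geq rpq+q$. Thus
\begin{equation}\label{vanish}
(\pi_{2r}A')_{p^r\kappa}=0\qquad\text{for all }r\geq1.
\end{equation}

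We construct the maps $X\to Z_i$ by induction, subject to the following
condition.
\begin{quote}
Condition $(*)$. For each active $p$, and the largest $r$ with $p^r\leq i$, the
induced Boolean map $A_r\to\cO(X)$ factors through $A'$.
\end{quote}

A map $X\to Z_1$ is a null-homotopy of $X_\kappa\to\Sph$. Such null-homotopies
exist, and their classes form a torsor under $\pi_1X_\kappa^\vee$. By the
Chinese remainder theorem, we may choose one which agrees modulo $p$ with the
pullback of $\xi_p$, for each of the finitely many active $p$. Then $(*)$ holds
for $i=1$.

Let $i>1$. To lift $X\to Z_{i-1}$ we need a null-homotopy of the obstruction
$X_{i\kappa}\to L_i$. If $i$ is not a prime power, its target is zero. If $i$ is
a power of a prime which is not active, its source is zero.

Let $i=p^r$ with $p$ active. By Proposition \ref{compare}, the composite of the
obstruction with $L_i\to\Sigma^{-2r}H\F_p$ is the image of $o_r$ under
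$A_{r-1}\to A'\to\cO(X)$. By \eqref{vanish}, $o_r$ is null in $A'$. Choose
a null-homotopy there; it extends our map to $A_r\to A'$.

Let $N$ be the fiber of $L_i\to\Sigma^{-2r}H\F_p$. By Proposition \ref{layers},
the spectrum $\map(X_{i\kappa},N)=X_{i\kappa}^\vee\wedge N$ is $1$-connective.
Hence the chosen null-homotopy lifts to a null-homotopy of the whole
obstruction. This defines $X\to Z_i$, and $(*)$ holds by the last assertion of
Proposition \ref{compare}. \qed

\section{The upper bound.}

\subsection{Polynomials with labeled roots.}

Define
\[
\cX(T)=\operatorname*{colim}_{M\in\cP_n^{\mathrm{op}}}T^{\Phi(M)}.
\]
Then $\cX(\emptyset)=\emptyset$, $\cX(*)\simeq*$, and $\Sp\cX$ is $n$-excisive.
By the Yoneda lemma, a natural map from $\cX$ to a functor $Y$ is a point of
$\lim_{\cP_n}Y(\Phi)$. For a finite set $S$, put $X(S)=\fs{\cX(S*T)}$. By (G1),
\[
X(S)_w=(P_w\Sp\cX)(S).
\]

For a functor $D$ from finite sets to spectra, let $\cre_lD$ be the total
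cofiber of the cube $U\mapsto D(U)$, $U\subseteq\{1,\dots,l\}$.

\begin{prop}\label{dim}
The spectrum $\nat(X(-)_w,D)$ has a finite filtration with quotients indexed by
$0\leq l\leq w$. The first term is $D(\emptyset)$. For $l\geq1$, the $l$-th
quotient is $(c-l+1)$-connective whenever $\cre_lD$ is $c$-connective.
\end{prop}

\begin{proof}
For a finite set $V$, the functor $P_w\Sp T^V$ is the limit of the functors
$\Sp T^U$ over the subsets $U\subseteq V$ with $|U|\leq w$. Indeed, this limit
is $w$-excisive, and the map to it has order $w+1$. The spectrum of natural maps
from it to $D$ is the colimit of the $D(U)$ over the same subsets.

Filter by $|U|$. The $l$-th quotient has $s$-th homotopy group
$(\pi_s\cre_lD)[V]$, naturally in $V$. Now put $V=\Phi(M)$, take the limit over
$\cP_n$, and apply Proposition \ref{coh}.
\end{proof}

\begin{crl}\label{hyp}
The filtered space $X=X(\emptyset)$ satisfies the assumptions of Theorem
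\ref{sphere} with $\kappa=\kappa(n)$.
\end{crl}

\begin{proof}
The spectra $X_w$ are finite, and $X_w=\Sp\cX(\emptyset)=0$ for $w\geq n$.
Apply Proposition \ref{dim} to the functor $D$ with $D(\emptyset)=\Sph$ and all
other values zero. Here $\nat(X(-)_w,D)=X_w^\vee$ and $\cre_lD=\Sph^l$.
So $X_w^\vee$ is connective, and $\pi_0X_w^\vee=H^0(X_w;\Z)$ is generated by the
augmentation $X_w\to\Sph$.

Let $p$ be any prime, and put $q=p^{v_p(n)}$. The functor $\cR(T)_w$ of
Section 4 is $w$-excisive. Hence $R(n)_w=\nat(P_w\Sp\cX,\cR_w)$. Evaluation at
$\emptyset$ gives a map $\pi_0R(n)_w\to H^0(X_w;\Z_{(p)})$ which takes $t^w$ to
the augmentation. By Proposition \ref{pi0}, the augmentation is $p$-locally
null for $w\geq q$. Since $\kappa\geq q$ for all $p$, the spectrum $X_w^\vee$ is
$1$-connective for $w\geq\kappa$.

Finally, suppose $p\kappa<n$. If $p\mid n$, then $pq<n$, and so
$\kappa\geq\kappa_p(n)=q+q/p$. Otherwise $q=1$ and $\kappa\geq2>1+1/p$.
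\end{proof}

\subsection{Proof of the upper bound in Theorem \ref{main}.}

Put $\kappa=\kappa(n)$ and $k=\kappa+2$. For a finite set $S$, let
\[
Z_i(S)=\fs{I_i(S^{*k}*T^{*\kappa})}.
\]
Then $Z_i(\emptyset)=Z_i$. The functor $L_i(S^{*k}*T^{*\kappa})$ is homogeneous
of degree $i\kappa$ in $T$. So Proposition \ref{limits} gives fiber sequences,
natural in $S$,
\begin{equation}\label{towerS}
Z_i(S)\to Z_{i-1}(S)\to\cK(L_i(S^{*k}),i\kappa).
\end{equation}
Theorem \ref{sphere} and Corollary \ref{hyp} provide compatible maps
$X(\emptyset)\to Z_i(\emptyset)$. We extend them, by induction on $i$, to
natural maps $X(S)\to Z_i(S)$.

Put $w=i\kappa$ and $D(S)=L_i(S^{*k})$. The obstruction at stage $i$ is
a natural map $X(-)_w\to D$, and we are given a null-homotopy of its value at
$\emptyset$. Let $D'$ be the functor which agrees with $D$ on nonempty sets and
has $D'(\emptyset)=0$. There is a fiber sequence
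\[
\nat(X(-)_w,D')\to\nat(X(-)_w,D)\to\map(X(\emptyset)_w,D(\emptyset)).
\]
For nonempty $S$ the join $S^{*k}$ is $(k-2)$-connected. By (G2), all values of
$D'$ are $c$-connective, where $c=i(k-2)+2=w+2$. So are all $\cre_lD'$.
By Proposition \ref{dim}, $\pi_0\nat(X(-)_w,D')=0$. Hence the null-homotopy
extends, and the induction is complete.

By \eqref{cofree}, \eqref{towerS} and induction on $i$, the map \eqref{points}
is an equivalence $I_i(S^{*k})\simeq\Map(*,Z_i(S))$. We thus obtain natural maps
\[
\cX(S)\to\Map(*,X(S))\to\Map(*,Z_i(S))\simeq I_i(S^{*k}).
\]
So $\lim_{\cP_n}I_i(\Phi^{*k})$ is nonempty for every $i$.

Each $\Phi(M)^{*k}$ is simply connected. For large $i$, the connectivity of
$\Phi(M)^{*k}\to I_i(\Phi(M)^{*k})$ therefore exceeds the dimension of the order
complex of $\cP_n$. Our point then lifts to $\lim_{\cP_n}\Phi^{*k}$. By
Proposition \ref{join}, $\tau(n)\leq k-1=\kappa(n)+1$. \qed

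\subsection{Remarks.}\mbox{}

1. The space of square-free polynomials has a compact deformation retract, on
which an $\eps$-root determines a root when $\eps$ is small. Hence the
$n$-sheeted covering of this space by the roots has Schwarz genus at most
$\kappa(n)+2$. Our lower bound uses polynomials with multiple roots, and we do
not claim it for this covering.

2. The value $\kappa(n)-1$ occurs when $n$ is a prime power. In the upper bound,
we pass from $\kappa$ to $\kappa+2$ join factors in order to compensate for two
shifts in the formula for $L_i$: the desuspension of each smash factor, and the
dimension $1-i$ of $\partial_i$. We do not know whether the value $\kappa(n)+1$
ever occurs.

\end{document}
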